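\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CO}{\mathcal O}
\newcommand{\BA}{\mathbb A}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\maxdeg}{maxdeg}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Near-Optimal Bounds for Systems of $p$-adic Quadratic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Artin's conjecture predicts that $r$ quadratic forms in more than $4r$ variables over a $p$-adic field have a common non-trivial zero. We prove that $(4+\varepsilon)r$ variables suffice once the residue field has more than $(20r^2)^{20/\varepsilon}$ elements. Earlier published results require either exponentially large residue fields or quadratically many variables. Over an arbitrary $p$-adic field, we obtain a zero-cycle of degree $1$ whose points have degree logarithmic in $r$.

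The proof rests on a Lang--Weil estimate for stable, possibly very singular, intersections of quadrics which is valid over fields of polynomial size.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{gvirtz}, Gvirtz characterises the families over a number field in which, at almost all places, every local fibre carries a zero-cycle of degree $1$. The motivation there is Artin's conjecture on $p$-adic forms, together with its version for zero-cycles due to Kato and Kuzumaki \cite{kk}. As with the Ax--Kochen theorem \cite{ak}, the question left open is how many places must be excluded. For intersections of quadrics, Heath-Brown gave an explicit answer.

\begin{theorem}\cite[Theorem 1 and Corollary 2]{hb}\label{thm:hb}
Let $K$ be a $p$-adic field whose residue field has $q$ elements. Any $r$ quadratic forms in $n$ variables over $K$ have a common non-trivial zero in each of the following cases:
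\begin{enumerate}
\item[(i)] $n>4r$ and $q\geq(2r)^r$;
\item[(ii)] $n>r^2$, $r\geq5$ and $q\geq4\cdot10^8r^2$.
\end{enumerate}
\end{theorem}

The bound $4r$ cannot be lowered, as one sees from $r$ anisotropic quaternary forms in disjoint sets of variables. Without a condition on $q$, Martin \cite{martin} shows that $2r^2+3$ variables suffice. Local solubility near $4r$ variables is of particular interest in view of the work of Kim and Yeon \cite{ky} on the circle method in this range. For cubic forms, Dietmann \cite{dietmann} has recently obtained a bound which is quadratic in $r$.

Case (i) has the right number of variables and case (ii) a residue field of polynomial size. We show that, up to a factor $1+\varepsilon$, both can be had at once.

\begin{theorem}\label{thm:main}
Let $K$ be a $p$-adic field whose residue field has $q$ elements, where $p=2$ is allowed. If
\[q^{\,n-4r}>(4nr)^{4n},\]
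then any $r$ quadratic forms in $n$ variables over $K$ have a common non-trivial zero.

In particular, for $0<\varepsilon\leq1$, such a zero exists whenever
\[n\geq(4+\varepsilon)r\qquad\text{and}\qquad q>(20r^2)^{20/\varepsilon}.\]
\end{theorem}

Following \cite{gvirtz}, write $\maxdeg Z$ for the largest degree of a closed point occurring in a zero-cycle $Z$. For zero-cycles, no place has to be excluded.

\begin{corollary}\label{cor:cycles}
Let $K$ be any $p$-adic field, $0<\varepsilon\leq1$ and $n\geq(4+\varepsilon)r$. Every intersection of $r$ quadrics in $\mathbb P^{n-1}_K$ has a zero-cycle $Z$ of degree $1$ with
\[\maxdeg Z\leq2+\frac{20\log(20r^2)}{\varepsilon\log q}.\]
\end{corollary}

For fixed $K$, the bound supplied by Theorem~\ref{thm:hb} has order $r\log r$.

These results fall short of Artin's conjecture for quadratic forms in two respects. The residue field still has to grow with $r$, and for $n=4r+1$ exactly, Theorem~\ref{thm:main} does not improve on Theorem~\ref{thm:hb}.

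Our framework is that of \cite{hb}. One minimises the system, following Birch and Lewis \cite{bl}, and counts smooth zeros of the reduction through the ranks of the forms in its span. Heath-Brown bounds the \emph{dimension} of the locus of forms of rank $h$ by a tangent space computation, which we reuse. Its \emph{degree}, however, is estimated by B\'ezout's theorem in $r$-dimensional space, and this costs a factor exponential in $r$ even when $h$ is small. The new point is that a form of rank $h$ is determined, up to $h$ linear parameters, by a single suitably chosen vector in its kernel. This vector depends on only $h$ further parameters. B\'ezout's theorem can therefore be applied in dimension $2h$, and the loss becomes comparable to the saving $q^{-h/2}$ in the Gauss sum.

\subsection{Notation and conventions}
Throughout, $k$ is a finite field with $q$ elements and $\bar k$ is an algebraic closure. We fix positive integers $n$ and $r$ and put
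\[D=2nr.\]
Subspaces are defined over $k$. Algebraic sets and their dimensions are taken over $\bar k$, and $\dim_yY$ is the largest dimension of a component of $Y$ through $y$. A $p$-adic field is a finite extension $K$ of $\mathbb Q_p$, with ring of integers $\CO$, uniformiser $\pi$ and residue field $k$.

\section{Preliminary definitions}
A \emph{system} consists of $k$-vector spaces $V$ and $\Lambda$, with $\dim V\leq n$ and $\dim\Lambda=r$, and a linear map $\lambda\mapsto Q_\lambda$ from $\Lambda$ to the quadratic forms on $V$. This map need not be injective. We set
\[B_\lambda(x,y)=Q_\lambda(x+y)-Q_\lambda(x)-Q_\lambda(y),\]
and write $W_\lambda$ for the kernel and $h(\lambda)$ for the rank of $B_\lambda$. The Jacobian at $x\in V$ is the linear map
\[\varphi_x:\Lambda\to V^*,\qquad\lambda\mapsto B_\lambda(x,\cdot).\]
A \emph{zero} is a vector $x\in V$ with $Q_\lambda(x)=0$ for all $\lambda$. It is \emph{smooth} if $\varphi_x$ is injective. For a subspace $N\subseteq V$, let
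\[\Lambda_N=\{\lambda\in\Lambda:Q_\lambda|_N=0\}.\]

\begin{definition}
Let $\kappa\geq2$ be a real number and $b\geq0$ an integer. A system is \emph{$(\kappa,b)$-stable} if every subspace $N\subseteq V$ satisfies
\[\kappa\dim\Lambda_N\leq\codim N+b.\]
\end{definition}

The restriction of a $(\kappa,b)$-stable system to a subspace of codimension $c$ is $(\kappa,b+c)$-stable. Taking $N=0$ in the definition gives
\begin{equation}\label{eq:top}
\kappa r\leq\dim V+b.
\end{equation}

We record three standard facts. The first allows us to treat all characteristics together.

\begin{lemma}\label{lem:squares}
Let $T\subseteq\Lambda$ and $W\subseteq V$ be subspaces such that $B_\mu$ vanishes on $W\times W$ for all $\mu\in T$. Then the common zeros in $W$ of the $Q_\mu$, $\mu\in T$, form a subspace of codimension at most $\dim T$ in $W$.
\end{lemma}
\begin{proof}
If $q$ is odd, each $Q_\mu|_W$ is zero. If $q$ is even, it has the shape $\sum c_ix_i^2$ and is thus the square of a linear form.
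\end{proof}

\begin{lemma}\label{lem:tangent}
Let $h=h(\lambda)$. If all $(h+1)\times(h+1)$ minors of $B_\lambda+\epsilon B_\mu$ vanish modulo $\epsilon^2$, then $B_\mu$ vanishes on $W_\lambda\times W_\lambda$.
\end{lemma}
\begin{proof}
Choose a basis $(v_i)$ of $V$ such that the $v_i$ with $i>h$ span $W_\lambda$. The upper left $h\times h$ minor $d$ of $B_\lambda$ is non-zero. Bordering it by row $i>h$ and column $l>h$ gives the minor $\epsilon\, d\,B_\mu(v_i,v_l)$ modulo $\epsilon^2$.
\end{proof}

\begin{lemma}\label{lem:bezout}
Let $Y\subseteq\BA^m$ be cut out by polynomials of degree at most $D$, and let $\delta\geq0$. At most $D^mq^\delta$ points $y\in Y\cap k^m$ satisfy $\dim_yY\leq\delta$.
\end{lemma}
\begin{proof}
By B\'ezout's theorem, the degrees of the irreducible components of $Y$ add up to at most $D^m$. A component of degree $d$ and dimension at most $\delta$ contains at most $dq^\delta$ points of $k^m$. Both statements are proved in \cite[\S2]{hb}.
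\end{proof}

\section{Forms of small rank}
In this section we fix a $(\kappa,b)$-stable system and assume $q\geq8nr$.

\subsection{The generic Jacobian}

\begin{lemma}\label{lem:corank}
There exists $x\in V\otimes\bar k$ such that $\dim\ker\varphi_x\leq b$.
\end{lemma}
\begin{proof}
Let $j$ be the largest rank of $\varphi_x$ for $x\in V\otimes\bar k$, and put $\delta=r-j$. We may assume $\delta\geq1$. Pick a $j\times j$ minor $\Delta(x)$ of $\varphi_x$ which is not the zero polynomial. Cramer's rule gives a polynomial map
\[\mu:V\times\BA^\delta\to\Lambda\]
over $k$, of degree at most $j+1\leq r$ and linear in its second argument, such that
\begin{equation}\label{eq:kernel}
B_{\mu(x,t)}(x,\cdot)=0
\end{equation}
identically, and such that $t\mapsto\mu(x,t)$ is an isomorphism onto $\ker\varphi_x$ whenever $\Delta(x)\neq0$.

Let $h$ be the largest rank of $B_{\mu(x,t)}$ over $\bar k$. The product of $\Delta$ with a non-zero $h\times h$ minor of $B_{\mu(x,t)}$ has degree at most $r+nr<q$. We can therefore fix a $k$-point $(x,t)$ at which it does not vanish. Put $\lambda=\mu(x,t)$, and let $T\subseteq\Lambda$ be the image of the differential $d\mu$ at this point.

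Varying $t$ shows that $T$ contains $\ker\varphi_x$. Differentiating \eqref{eq:kernel} in the direction $y\in V$ gives
\[\varphi_x\bigl(d\mu(y,0)\bigr)=-B_\lambda(y,\cdot),\]
so $\varphi_x(T)$ has dimension at least $h$. Hence $\dim T\geq\delta+h$.

On the other hand, the $(h+1)\times(h+1)$ minors vanish identically on the image of $\mu$. By Lemma~\ref{lem:tangent}, $B_\nu$ vanishes on $W_\lambda\times W_\lambda$ for all $\nu\in T$. By Lemma~\ref{lem:squares}, $T\subseteq\Lambda_N$ for a subspace $N$ of codimension at most $h+\dim T$. Stability yields
\[2\dim T\leq h+\dim T+b.\]
Thus $\delta+h\leq\dim T\leq h+b$.
\end{proof}

\subsection{Counting through a kernel vector}
The exponent of $D$ in the next estimate does not involve $r$.

\begin{proposition}\label{prop:count}
Let $Y\subseteq\Lambda\otimes\bar k$ be cut out by polynomials of degree at most $2n$. For an integer $h\geq0$ and a real number $\delta\geq0$, the set
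\[S=\{\lambda\in Y\cap\Lambda:h(\lambda)=h,\ \dim_\lambda Y\leq\delta\}\]
has at most $2D^{2h+b}q^\delta$ elements.
\end{proposition}
\begin{proof}
Put $e=h+b$. If $e\geq r$, apply Lemma~\ref{lem:bezout} to $Y$. If $e=0$, then $S\subseteq\{0\}$ by Lemma~\ref{lem:corank}. So assume $1\leq e<r$ and put $j=r-e$. By \eqref{eq:top}, we have $h<n$.

\textbf{Construction of a chart.} Choose vectors
\[u_0,\dots,u_h,\ w_1,\dots,w_j\in V,\qquad\mu_1,\dots,\mu_r\in\Lambda.\]
For $a\in\BA^h$ and $\lambda\in\Lambda\otimes\bar k$, set
\begin{gather*}
x(a)=u_0+\sum_{i=1}^ha_iu_i,\qquad
\Delta(a)=\det\bigl(B_{\mu_l}(x(a),w_i)\bigr)_{1\leq i,l\leq j},\\
d(\lambda)=\det\bigl(B_\lambda(u_i,u_l)\bigr)_{1\leq i,l\leq h}.
\end{gather*}
If $d(\lambda)\neq0$, there is a unique $a=a_\lambda$ such that
\begin{equation}\label{eq:orth}
B_\lambda(x(a),u_i)=0\qquad(1\leq i\leq h).
\end{equation}
If moreover $h(\lambda)=h$, then $V$ is the direct sum of $W_\lambda$ and the span of $u_1,\dots,u_h$, and therefore $x(a_\lambda)\in W_\lambda$.

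We say that our choice \emph{catches} $\lambda\in S$ if $\mu_1,\dots,\mu_r$ is a basis of $\Lambda$, $d(\lambda)\neq0$ and $\Delta(a_\lambda)\neq0$.

\textbf{Some choice catches half of $S$.} Fix $\lambda\in S$ and regard the coordinates of the $u_i$, $w_i$ and $\mu_l$ as indeterminates. By Cramer's rule, $\tilde x=d(\lambda)x(a_\lambda)$ is polynomial of degree at most $2h+1$. The choice catches $\lambda$ precisely when
\[P_\lambda=d(\lambda)\cdot\det(\mu_1,\dots,\mu_r)\cdot\det\bigl(B_{\mu_l}(\tilde x,w_i)\bigr)_{1\leq i,l\leq j}\]
does not vanish. Since $h\leq n-1$ and $j\leq r-1$,
\[\deg P_\lambda\leq2h+r+j(2h+3)\leq4nr.\]

We check that $P_\lambda$ is not the zero polynomial. The restriction of the system to $W_\lambda$ is $(\kappa,e)$-stable. Lemma~\ref{lem:corank} thus provides $u_0\in W_\lambda\otimes\bar k$ for which $\varphi_{u_0}$ has rank at least $j$. Take for $u_1,\dots,u_h$ a basis of a complement of $W_\lambda$, so that $d(\lambda)\neq0$ and $a_\lambda=0$. The $w_i$ and the basis $(\mu_l)$ can then be chosen with $\Delta(0)\neq0$.

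By the Schwartz--Zippel lemma and $q\geq8nr$, at least half of all choices over $k$ catch $\lambda$. Averaging over $\lambda$, some choice catches at least half of $S$. We fix such a choice.

\textbf{B\'ezout's theorem in the chart.} For $t\in\BA^e$, put $\nu(t)=\sum_{l=1}^et_l\mu_{j+l}$. Cramer's rule gives a polynomial map
\[\Phi:\BA^h\times\BA^e\to\Lambda,\qquad\Phi(a,t)=\Delta(a)\nu(t)+\sum_{l=1}^jc_l(a,t)\mu_l,\]
of degree at most $j+1\leq r$, with the following property. Whenever $\Delta(a)\neq0$, the map $t\mapsto\Phi(a,t)$ is a linear isomorphism onto
\[\{\lambda:B_\lambda(x(a),w_i)=0\text{ for }1\leq i\leq j\}.\]
Let $Y'\subseteq\BA^{h+e}$ be the set of $(a,t)$ such that $\lambda=\Phi(a,t)$ lies in $Y$ and satisfies \eqref{eq:orth}. It is cut out by polynomials of degree at most $\max(2nr,r+1)=D$.

Let $U\subseteq Y'$ be the open subset where $\Delta(a)\neq0$ and $d(\Phi(a,t))\neq0$. On $U$, the value $\Phi(a,t)$ determines first $a$, through \eqref{eq:orth}, and then $t$. So $\Phi:U\to Y$ is injective, and
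\[\dim_yY'\leq\dim_{\Phi(y)}Y\qquad(y\in U).\]

If $\lambda$ is caught, then $x(a_\lambda)\in W_\lambda$, so $\lambda=\Phi(a_\lambda,t)$ for some $t\in k^e$. The point $y=(a_\lambda,t)$ is $k$-rational, lies in $U$, and has $\dim_yY'\leq\delta$. By Lemma~\ref{lem:bezout}, at most $D^{h+e}q^\delta$ elements of $S$ are caught. As $h+e=2h+b$, the proposition follows.
\end{proof}

\section{Smooth zeros over the residue field}
Fix $\kappa>2$, and assume in this section that
\[\theta:=D^2q^{1/\kappa-1/2}\leq\tfrac14.\]
This implies $q\geq8nr$. Let $\psi$ be a non-trivial additive character of $k$, and define
\[G(\lambda)=\frac1{\#V}\sum_{x\in V}\psi(Q_\lambda(x)).\]
By orthogonality of characters, the number of zeros of the system is
\begin{equation}\label{eq:zeros}
q^{\dim V-r}\sum_{\lambda\in\Lambda}G(\lambda).
\end{equation}

\begin{proposition}\label{prop:gauss}
For a $(\kappa,b)$-stable system and every $h\geq0$,
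\[\sum_{h(\lambda)=h}|G(\lambda)|\leq2\bigl(Dq^{1/\kappa}\bigr)^b\theta^h.\]
Moreover, $G(\lambda)=0$ unless $Q_\lambda$ vanishes on $W_\lambda$.
\end{proposition}
\begin{proof}
Squaring gives
\[|G(\lambda)|^2=\frac1{\#V}\sum_{y\in W_\lambda}\psi(Q_\lambda(y)).\]
On $W_\lambda$, the form $Q_\lambda$ is either zero or, for even $q$, the square of a non-zero linear form. In the second case the sum vanishes. In the first, $|G(\lambda)|=q^{-h(\lambda)/2}$. It remains to count the $\lambda$ of the first kind with $h(\lambda)=h$.

Fix a basis of $V$. Each choice of $h$ rows and $h+1$ columns of the matrix of $B_\lambda$ gives a vector $v(\lambda)\in V$, whose entries in the chosen columns are the signed maximal minors of this submatrix and whose other entries are zero. When $h(\lambda)=h$, these vectors lie in $W_\lambda$ and span it. Let $Y$ be cut out by the $(h+1)\times(h+1)$ minors of $B_\lambda$ and by all the polynomials $Q_\lambda(v(\lambda))$. If $h=\dim V$, there are no equations. Otherwise, they have degree at most $2h+1\leq2n$.

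Every $\lambda$ to be counted lies in $Y$. Let $\mu$ be a tangent vector at $\lambda$ to the scheme defined by these equations. By Lemma~\ref{lem:tangent}, $B_\mu$ vanishes on $W_\lambda\times W_\lambda$. The derivative of $Q_\lambda(v(\lambda))$ in the direction $\mu$ is
\[Q_\mu(v(\lambda))+B_\lambda\bigl(v(\lambda),dv(\mu)\bigr)=Q_\mu(v(\lambda)),\]
so $Q_\mu$ also vanishes on a spanning set of $W_\lambda$. Hence $\mu\in\Lambda_{W_\lambda}$, and stability gives
\[\dim_\lambda Y\leq(h+b)/\kappa.\]
By Proposition~\ref{prop:count}, the sum in question is at most $2D^{2h+b}q^{(h+b)/\kappa}q^{-h/2}$, as claimed.
\end{proof}

We can now prove the Lang--Weil estimate announced in the abstract.

\begin{theorem}\label{thm:finite}
A $(\kappa,0)$-stable system with $\dim V=n$ has $q^{n-r}(1+E)$ smooth zeros, where $|E|\leq3\theta^2$. In particular, it has a smooth zero.
\end{theorem}
\begin{proof}
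\textbf{Counting all zeros.} If $\lambda\neq0$ and $G(\lambda)\neq0$, then $\lambda\in\Lambda_{W_\lambda}$, and so $h(\lambda)\geq2$. Proposition~\ref{prop:gauss} gives
\[\sum_{\lambda\neq0}|G(\lambda)|\leq\sum_{h\geq2}2\theta^h\leq\tfrac83\theta^2.\]
By \eqref{eq:zeros}, the number of zeros differs from $q^{n-r}$ by at most $\frac83\theta^2q^{n-r}$.

\textbf{Counting singular zeros.} For $\lambda\neq0$, put
\begin{align*}
T_\lambda&=\{\mu\in\Lambda:B_\mu\text{ vanishes on }W_\lambda\times W_\lambda\},\\
N_\lambda&=\{x\in W_\lambda:Q_\mu(x)=0\text{ for all }\mu\in T_\lambda\}.
\end{align*}
By Lemma~\ref{lem:squares}, $N_\lambda$ is a subspace; for odd $q$ it equals $W_\lambda$. Denote its codimension in $V$ by $c(\lambda)\geq h(\lambda)$. A zero which is not smooth lies in $W_\lambda$ for some $\lambda\neq0$, and hence in $N_\lambda$.

Since $\lambda\in T_\lambda\subseteq\Lambda_{N_\lambda}$, stability gives
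\[1\leq\dim T_\lambda\leq c(\lambda)/\kappa.\]
In particular $c(\lambda)\geq2$. By Lemma~\ref{lem:tangent}, the locus where $B_\mu$ has rank at most $h(\lambda)$ has dimension at most $c(\lambda)/\kappa$ at $\lambda$. Applying Proposition~\ref{prop:count} to these loci, the number of $\lambda\neq0$ with $c(\lambda)=c$ is at most
\[\sum_{h\leq c}2D^{2h}q^{c/\kappa}\leq4D^{2c}q^{c/\kappa}.\]

For such a $\lambda$, the restriction of the system to $N_\lambda$ is $(\kappa,c)$-stable. By \eqref{eq:zeros} and Proposition~\ref{prop:gauss}, it has at most
\[q^{n-c-r}\cdot\tfrac83\bigl(Dq^{1/\kappa}\bigr)^c\]
zeros. Now $D^3q^{2/\kappa-1}=\theta^2/D$, and $D\geq4$ by \eqref{eq:top}. The number of zeros which are not smooth is therefore at most
\[\frac{32}3q^{n-r}\sum_{c\geq2}\Bigl(\frac{\theta^2}D\Bigr)^c\leq\frac43\theta^4q^{n-r}\leq\frac1{12}\theta^2q^{n-r}.\]
Adding the two errors gives $|E|\leq3\theta^2<1$.
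\end{proof}

\section{Solubility over $p$-adic fields}
Let $K$ be a $p$-adic field, and let $Q:K^n\to K^r$ be given by $r$ quadratic forms with coefficients in $\CO$. We normalise the Haar measure by $\vol(\CO^n)=1$.

\subsection{Minimisation at finite depth}
We minimise modulo a fixed power of $\pi$. A minimal model then exists without any non-degeneracy assumption on $Q$.

\begin{proposition}\label{prop:density}
Let $\kappa>2$ satisfy $D^2q^{1/\kappa-1/2}\leq\frac14$. Then for every $m\geq1$,
\[\vol\{x\in\CO^n:Q(x)\in\pi^m\CO^r\}\geq q^{-n-\kappa rm}.\]
\end{proposition}
\begin{proof}
Consider the pairs $(L,M)$ of lattices of full rank with
\[L\subseteq\CO^n,\qquad\pi^m\CO^r\subseteq M\subseteq\CO^r,\qquad Q(L)\subseteq M,\]
and put
\[f(L,M)=\len(\CO^n/L)-\kappa\len(\CO^r/M).\]
We have $f(\CO^n,\CO^r)=0$, and only finitely many pairs have $f\leq0$. Fix a pair at which $f$ is minimal.

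Choose a basis $e_1,\dots,e_r$ of $M$ such that the $\pi^{a_i}e_i$ form a basis of $\pi^m\CO^r$, with $a_i\geq1$ for $i\leq s$ and $a_i=0$ for $i>s$. Write $Q=\sum F_ie_i$. The forms $F_i$ are integral on $L$. Reducing $F_1,\dots,F_s$ modulo $\pi$ gives a system with $V=L/\pi L$ and $\Lambda=k^s$.

This system is $(\kappa,0)$-stable. Indeed, for a subspace $N\subseteq V$, let $L'\subseteq L$ be its preimage, and let
\[M'=\Bigl\{\sum y_ie_i\in M:\sum_{i\leq s}\lambda_i\bar y_i=0\text{ for all }\lambda\in\Lambda_N\Bigr\}.\]
Then $\pi^m\CO^r\subseteq M'$ and $Q(L')\subseteq M'$. By minimality,
\[0\leq f(L',M')-f(L,M)=\codim N-\kappa\dim\Lambda_N.\]

If $s\geq1$, Theorem~\ref{thm:finite} applies with $s$ in place of $r$, since this only decreases $\theta$. It gives $x_0\in L$ whose reduction is a smooth zero. If $s=0$, take $x_0=0$. By Hensel's lemma, the congruences
\[F_i(x)\equiv0\pmod{\pi^{a_i}}\qquad(i\leq s)\]
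hold on a proportion $\prod_{i\leq s}q^{1-a_i}$ of the coset $x_0+\pi L$. For $x\in L$, they are equivalent to $Q(x)\in\pi^m\CO^r$. The volume to be estimated is thus at least $q^{-n-A}$, where
\[A=\len(\CO^n/L)+\sum_ia_i.\]
Finally, $f(L,M)\leq0$ and $\sum_ia_i=rm-\len(\CO^r/M)$, so
\[A\leq rm+(\kappa-1)\len(\CO^r/M)\leq\kappa rm.\qedhere\]
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After scaling, the forms have coefficients in $\CO$. The hypothesis implies $n>4r$ and is equivalent to
\[D^2q^{2r/n-1/2}<\tfrac14.\]
We can therefore choose $\kappa$ with $2<\kappa<n/(2r)$ to which Proposition~\ref{prop:density} applies.

Suppose that $Q$ has no non-trivial zero. By compactness, there is an integer $C$ such that $Q(x)\notin\pi^C\CO^r$ for all $x\in\CO^n\setminus\pi\CO^n$. By homogeneity, $Q(x)\in\pi^m\CO^r$ then forces every coordinate of $x$ to have valuation at least $(m-C)/2$. Proposition~\ref{prop:density} gives
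\[q^{-n-\kappa rm}\leq q^{-n(m-C)/2}\]
for all $m\geq1$. Since $\kappa r<n/2$, this fails for large $m$.

For the second assertion, set some variables equal to zero so that $n=\lceil(4+\varepsilon)r\rceil\leq5r$. Then $4nr\leq20r^2$ and $4n/(n-4r)\leq20/\varepsilon$, and the first assertion applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cycles}]
Let $g$ be the least integer exceeding $20\log(20r^2)/(\varepsilon\log q)$. By Theorem~\ref{thm:main}, the intersection has points over the unramified extensions of $K$ of degrees $g$ and $g+1$. The corresponding closed points have coprime degrees, both at most $g+1$. A suitable integral combination of them has degree $1$.
\end{proof}

\begin{remark}
No smoothness or irreducibility has been assumed, over $K$ or over $k$. In Theorem~\ref{thm:finite}, the singular locus may have bounded codimension while $r$ grows, as it does in the following example.
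\end{remark}

\begin{example}
Polynomial growth of $q$ is necessary for the point count in Theorem~\ref{thm:finite}. Fix an integer $t\geq3$ and consider the forms
\[Q_i=\sum_{l=1}^tx_{il}y_{il}\qquad(1\leq i\leq r)\]
in $n=2tr$ variables. A subspace of $k^r$ of dimension $\delta$ contains a vector with at least $\delta$ non-zero coordinates. The corresponding form has rank at least $2t\delta$, so it vanishes on no subspace of codimension less than $t\delta$. The system is therefore $(t,0)$-stable.

A zero is smooth precisely when none of its $r$ blocks of variables vanishes. Hence the number of smooth zeros is
\[q^{n-r}\bigl((1-q^{-t})(1+q^{1-t})\bigr)^r.\]
The ratio to $q^{n-r}$ stays bounded only if $r=O(q^{t-1})$. Thus a version of Theorem~\ref{thm:main} with $q$ independent of $r$ cannot be obtained by showing that every stable reduction has about $q^{n-r}$ smooth zeros.
\end{example}

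\end{document}
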